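\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Rot}{\mathbf{Rot}}
\newcommand{\Alg}{\mathcal{N}}
\newcommand{\Tuv}{\mathcal{T}}
\newcommand{\Lp}{\mathfrak{L}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Cc}{\mathcal{C}^{\infty}_{\mathrm{c}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}

\title{Delocalization of Light in Statistically Self-Dual Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

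\begin{document}
\maketitle

\begin{abstract}
We prove that a class of random Maxwell operators in $d=3$ is dynamically delocalized in every frequency window and at every disorder strength: the time-averaged mean square displacement diverges. The material weights need only be bounded and measurable, and helicity need not be conserved. It suffices that the scatterers carry independent, uniformly distributed duality angles, so that electromagnetic duality is a symmetry of the ensemble. When each realization is self-dual, for instance when $\varepsilon=\mu$, we show in addition that the divergence is at least logarithmic and that the fourth moment reaches order $t^{4/3}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Disorder can bring the transport of light to a halt. Figotin and Klein proved that this happens near the band edges of randomly perturbed photonic crystals \cite{FK97}. Yet in three dimensions light is notoriously hard to localize (see e.~g.\ \cite{Y23}), and one would like to know which properties of a medium \emph{forbid} localization, however strongly it scatters.

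One candidate is electromagnetic duality, the symmetry which rotates electric into magnetic fields. Media with this symmetry conserve helicity \cite{FC13}, and Micklitz and Altland have argued on field-theoretic grounds that they are topologically protected against localization \cite{MA24}. Their analysis also indicates that strong disorder combined with helicity mixing may restore localization. This leaves two questions. Can the protection be proven? And does it survive if duality is broken by every realization of the medium and holds only statistically? We answer both in the affirmative, the second for media built from independent duality angles.

\medskip
\noindent
Let us describe the setting. In a lossless medium the field $\Psi=(\mathbf{E},\mathbf{H})$ obeys
\begin{align}
\ii\, w\, \partial_t \Psi = \Rot\, \Psi ,
\qquad
\Rot := \Lambda\otimes\mathbf{curl},
\qquad
\Lambda := \begin{pmatrix} 0 & +\ii \\ -\ii & 0 \end{pmatrix}.
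\end{align}
The diagonal blocks of the hermitian $6\times 6$ matrix $w(x)$ are the permittivity $\varepsilon$ and the permeability $\mu$, while the offdiagonal blocks describe magnetoelectric coupling. In terms of $\psi=w^{1/2}\Psi$ the energy density is $\frac12|\psi|^2$, and the dynamics are generated by the \emph{Maxwell operator}
\begin{align}
M := w^{-1/2}\,\Rot\, w^{-1/2} \qquad \text{on } L^2(\R^3,\C^6).
\end{align}
The \emph{duality rotations} $\e^{\ii t\Lambda}$ turn the pair $(\mathbf{E},\mathbf{H})$ by the angle $t$. They commute with $\Rot$, but in general not with $w$.

The disorder has two components, $\omega=(\omega_0,\theta)$. The first is drawn from an arbitrary standard probability space with a measure-preserving action of $\Z^3$. The second is a family $\theta=(\theta_\gamma)_{\gamma\in\Z^3}$ of angles which are uniformly distributed in $\R/2\pi\Z$ and independent of each other and of $\omega_0$. We write $\tau$ for the joint action, where $(\tau_\delta\theta)_\gamma=\theta_{\gamma-\delta}$.

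\begin{assumption}[Material weights]\label{ass:weights}
The hermitian matrix $w_\omega(x)$ is a Borel function of $(\omega,x)$ which satisfies $w_{\tau_\delta\omega}(x)=w_\omega(x-\delta)$ and $w_-\le w_\omega(x)\le w_+$ for constants $0<w_-\le 1\le w_+<\infty$.
\end{assumption}

\begin{assumption}[Statistical duality]\label{ass:duality}
\leavevmode
\begin{enumerate}[(i)]
\item There is $r>0$ such that $w_\omega(x)$ depends on $\theta$ only through the $\theta_\gamma$ with $|\gamma-x|\le r$. It is smooth in these angles, and each derivative is bounded uniformly in $(\omega,x)$.
\item Adding the same $t\in\R$ to all angles turns $w_\omega(x)$ into $\e^{\ii t\Lambda}\,w_\omega(x)\,\e^{-\ii t\Lambda}$.
\end{enumerate}
We call the medium \emph{self-dual} if $w_\omega$ does not depend on $\theta$.
\end{assumption}

We require neither regularity in $x$ nor a bound on the contrast $w_+/w_-$. For self-dual media (ii) says $[w,\Lambda]=0$. This covers all stationary media with $\varepsilon=\mu$ and, after rescaling $\mathbf{H}$, all those of constant impedance. The basic example which is \emph{not} self-dual is
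\begin{align}\label{eq:example}
w_\omega(x) = 1+\sum_{\gamma\in\Z^3} h_\gamma(x-\gamma)
\begin{pmatrix}
\cos^2\theta_\gamma & \cos\theta_\gamma\,\sin\theta_\gamma\\
\cos\theta_\gamma\,\sin\theta_\gamma & \sin^2\theta_\gamma
\end{pmatrix},
\end{align}
where $\omega_0=(h_\gamma)$ is any stationary family of uniformly bounded, non-negative functions supported in a fixed ball. The scatterers may overlap and have random shapes, positions and strengths. The one labeled by $\gamma$ is dielectric for $\theta_\gamma=0$, magnetic for $\theta_\gamma=\pi/2$ and of Tellegen type in between. All of them mix the two helicities.

Transport is measured by the moments of the energy distribution. A \emph{frequency window} is a real function $g\in\Cc(\R\setminus\{0\})$ which equals $1$ on some open interval. With $\chi_\gamma$ the characteristic function of $\gamma+[0,1)^3$, we set
\begin{align}
m_p(t) := \E\,\bigl\| |X|^{p/2}\,\e^{-\ii tM} g(M)\,\chi_0\bigr\|_{\HS}^2 ,
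\qquad
\overline{m}_2(T) := \frac1T\int_0^T \dd t\; m_2(t).
\end{align}
Dynamical localization on $\supp g$ would make all of these bounded in time. Our main result excludes this already for the averaged second moment.

\begin{thm}[Delocalization at all frequencies]\label{thm:main}
Suppose Assumptions~\ref{ass:weights} and \ref{ass:duality} hold.
\begin{enumerate}[(i)]
\item For every frequency window, $\displaystyle\lim_{T\to\infty}\overline{m}_2(T)=\infty$.
\item If $\tau$ is ergodic, then $\sigma(M)=\R$ almost surely.
\end{enumerate}
\end{thm}

When helicity is conserved, we also obtain rates.

\begin{thm}[Rates for self-dual media]\label{thm:rates}
Suppose in addition that the medium is self-dual. Then for every frequency window:
\begin{enumerate}[(i)]
\item $\displaystyle\liminf_{T\to\infty}\ \overline{m}_2(T)/\ln T>0$
\item $\displaystyle\limsup_{t\to\infty}\ t^{-4/3}\,m_4(t)>0$
\end{enumerate}
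\end{thm}

Duality invariance of the distribution of $w$ would not be enough for Theorem~\ref{thm:main}, since \emph{any} medium acquires it when it is rotated by one common random angle. Independence enters twice. It allows us to twist the angles along a helix, $\theta_\gamma\mapsto\theta_\gamma+a\gamma_3$, without changing their distribution. The pitch $a$ then plays the role of a crystal momentum, and we can define a winding number with respect to $(k_1,k_2,a)$ to which the two helicities contribute with the \emph{same} sign. Secondly, independence prevents the twist from splitting eigenvalues to first order. This forces the winding number to vanish if the mean square displacement stays bounded.

\medskip
\noindent
The paper is organized as follows. Section~\ref{sec:maxwell} introduces the twisted Maxwell operator, and Section~\ref{sec:winding} computes its winding number. Theorems~\ref{thm:main} and \ref{thm:rates} are proven in Sections~\ref{sec:deloc} and \ref{sec:rates}, and we compare them with earlier work in Section~\ref{sec:literature}. Appendix~\ref{app} collects what we need about the trace per unit volume.

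\subsection{Notation and remarks}

Since $\omega$ labels the disorder, frequencies are denoted by $\lambda$. We usually suppress $\omega$, and we identify $\Lambda$ with $\Lambda\otimes\mathrm{id}_{\C^3}$. Scalar products are antilinear in the first argument. With $v^\times$ the matrix of the cross product with $v$, we have
\[
\Rot=A\cdot(-\ii\nabla), \qquad A_j:=\Lambda\otimes \ii e_j^\times ,
\]
and the hermitian matrices $A_j$ commute with $\Lambda$.

The algebra of bounded covariant operators is $\Alg$, and $\Tuv(Y)=\E\Tr(\chi_0Y\chi_0)$ is its trace per unit volume. The associated non-commutative $L^p$-spaces are $\Lp^p$, with norms $\|\cdot\|_p$, whereas $\|\cdot\|$ is the operator norm. We write $P_\lambda:=1_{\{\lambda\}}(M)$, and $Q^\perp:=1-Q$ for any projection $Q$. Constants $c,C>0$ may depend on the medium and the window, but not on time parameters.

\section{The random Maxwell operator}\label{sec:maxwell}

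The operator $\Rot$ is selfadjoint on its maximal domain, and hence so is $M$ on $w^{1/2}\mathfrak{D}(\Rot)$ (cf.\ \cite{BS87} and \cite[Theorem~2.1]{DL14}). As in \cite[Section~3.3]{DL14}, we keep the gradient fields in the Hilbert space, so that changes of momentum are bounded perturbations on a fixed domain. They are removed only by applying functions which vanish near $\lambda=0$. In this way we never have to differentiate the projection onto the source-free fields, which is singular at zero momentum.

\subsection{The density of states}

Although $M$ is not elliptic, it has a finite density of states away from $0$. Bounds of this type are well known \cite{FK97}, and we include a short proof.

\begin{lem}\label{lem:dos}
Let $S\subset[-b,b]\setminus\{0\}$ be a Borel set. Then $\Tuv\bigl(1_S(M)\bigr)$ is bounded by a constant which depends only on $b\,w_+$. In particular, almost surely $1_K(X)\,1_S(M)$ is Hilbert--Schmidt for all balls $K$.
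\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the divergence-free fields, and let $\Pi_\rho$ be its part with wave numbers $|\xi|\le\rho:=2bw_+$. Put $Q=1_S(M)$, pick $\psi\in\ran Q$ and set $\Psi=w^{-1/2}\psi$. As $\psi$ lies in the range of $M$, the field $w^{1/2}\psi$ is divergence-free, so that
\[
\|\psi\|^2=\langle w^{1/2}\psi,\Pi\Psi\rangle\le w_+^{1/2}\,\|\psi\|\,\|\Pi\Psi\| .
\]
If $\Pi_\rho\Psi=0$, then also $\rho\|\Pi\Psi\|\le\|\Rot\,\Psi\|\le w_+^{1/2}b\|\psi\|$, and the two estimates yield $\psi=0$. Thus $\Pi_\rho w^{-1/2}Q$ is injective on $\ran Q$. The partial isometry $V\in\Alg$ in its polar decomposition satisfies $V^*V=Q$ and $VV^*\le\Pi_\rho$. Therefore $\Tuv(Q)\le\Tuv(\Pi_\rho)<\infty$.
\end{proof}

\subsection{Twisting the Maxwell operator}

For $p=(k,a,s)\in\R^3\times\R\times[0,1]$ we define
\begin{align}
D_p &:= \Rot+k\cdot A+a\,\Lambda A_3 , \notag\\
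w_p(x) &:= (1-s)+s\,w_{(\omega_0,\theta^{a,x})}(x),
\qquad \theta^{a,x}_\gamma:=\theta_\gamma+a(\gamma_3-x_3),\\
M_p &:= w_p^{-1/2}\,D_p\,w_p^{-1/2}. \notag
\end{align}
Only the differences $\gamma_3-x_3$ occur, so every $M_p$ is covariant. We recover $M$ at $p=(0,0,1)$, while $s=0$ corresponds to the vacuum. We abbreviate $\partial_j:=\partial_{k_j}$.

\begin{prop}[Properties of the twisted family]\label{prop:twist}
Let $\varphi\in\Cc(\R\setminus\{0\})$.
\begin{enumerate}[(i)]
\item For $p'=(k',a',0)$ put $G:=\e^{\ii(k'\cdot X+a'\Lambda X_3)}$, and let $\omega'$ arise from $\omega$ by $\theta_\gamma\mapsto\theta_\gamma+a'\gamma_3$. Then $M_{p+p'}(\omega)=G^*\,M_p(\omega')\,G$ for all $p$.
\item The map $p\mapsto\varphi(M_p)$ is smooth with values in $\Alg\cap\Lp^1$.
\item The trace per unit volume of any product of such operators and their $p$-derivatives is independent of $k$ and $a$.
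\end{enumerate}
\end{prop}

\begin{proof}
(i) Clearly $G^*D_pG=D_{p+p'}$. By Assumption~\ref{ass:duality}~(ii), conjugating the weight at $x$ with $G(x)$ subtracts $a'x_3$ from all angles. Hence $G^*w_p(\omega')G=w_{p+p'}(\omega)$.

(ii) By Assumption~\ref{ass:duality}~(i), $w_p$ and $w_p^{1/2}$ are smooth in $p$ in the norm of $\Alg$. So is
\begin{align}\label{eq:resolvent}
(M_p-z)^{-1}=w_p^{1/2}\,(D_p-z\,w_p)^{-1}\,w_p^{1/2},
\end{align}
and for $z$ in a bounded set each derivative is bounded by a power of $|\mathrm{Im}\,z|^{-1}$. The Helffer--Sj\"ostrand formula shows that $\varphi(M_p)$ is smooth in norm.

The map $\omega\mapsto\omega'$ preserves the probability measure, and $G$ commutes with $\chi_0$. Thus (i) and Lemma~\ref{lem:dos} bound $\|\varphi(M_p)\|_1$ uniformly in $p$. Now write $\varphi=\varphi\,\eta^N$, where $\eta\in\Cc(\R\setminus\{0\})$ equals $1$ on $\supp\varphi$. By the Leibniz rule, a derivative of order at most $N$ is a sum of products which each contain an undifferentiated factor. All derivatives are therefore locally bounded in $\Lp^1$, and Taylor's formula gives smoothness in $\Lp^1$.

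(iii) As $G$ and $\omega'$ do not depend on $p$, the relation in (i) carries over to derivatives and products. It remains to take $\E\Tr(\chi_0\,\cdot\,\chi_0)$.
\end{proof}

By (i), $\varphi(M)$ preserves the domain of $X_j$ and $\partial_j\varphi(M)=\ii[\varphi(M),X_j]$. The bounds in (ii) involve only finitely many derivatives of $\varphi$. For $\varphi_t(\lambda):=\e^{-\ii t\lambda}g(\lambda)$ they grow polynomially in $t$, and so the moments $m_2$ and $m_4$ are locally bounded. Expanding the commutators and using that $X_j\chi_0$ is bounded, we find
\begin{align}\label{eq:moments}
\|\partial_j\varphi_t(M)\|_2^2\le C\bigl(1+m_2(|t|)\bigr),
\qquad
\|\partial_j^2\varphi_t(M)\|_2^2\le C\bigl(1+m_4(|t|)\bigr).
\end{align}
Negative times are covered by taking adjoints.

\section{The helicity winding number}\label{sec:winding}

Let $F$ be the smooth step function which vanishes on $(-\infty,0]$, equals $1$ on $[1,\infty)$ and is given by $\e^{-1/x}/(\e^{-1/x}+\e^{-1/(1-x)})$ in between. To an interval $J=(\lambda_1,\lambda_2)$ with compact closure in $\R\setminus\{0\}$ we associate
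\[
u(\lambda):=\exp\Bigl(2\pi\ii\,F\Bigl(\frac{\lambda-\lambda_1}{\lambda_2-\lambda_1}\Bigr)\Bigr),
\qquad U:=u(M_p),
\qquad P:=1_J(M).
\]
Unitaries of this form are familiar from the theory of edge currents \cite{KRS02}. The function $u$ equals $1$ outside of $J$ and maps $J$ injectively into the rest of the unit circle. For $n\in\N$ and $\sharp=1,2,3,a$ we introduce the skew-adjoint operators
\begin{align}\label{eq:cocycle}
L^{(n)}_\sharp:=U^{-n}\,\partial_\sharp (U^n)=\sum_{m=0}^{n-1}\alpha^m(L_\sharp)\in\Alg\cap\Lp^1 ,
\end{align}
where $L_\sharp:=L_\sharp^{(1)}$ and $\alpha(Y):=U^{-1}YU$. Unless stated otherwise, they are evaluated at $p=(0,0,1)$. Note that $\alpha$ acts unitarily on $\Lp^2$. Since $\sqrt{\sin\pi F}$ is smooth, $u-1$ is a product of two smooth functions which vanish outside of $J$, and the Leibniz rule gives
\begin{align}\label{eq:corner}
P^\perp L_\sharp\, P^\perp=0 .
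\end{align}

\subsection{Computation of the winding number}

\begin{prop}[Sum rule]\label{prop:sumrule}
There is a number $\kappa$ with $|\kappa|=4/\pi$ such that
\[
\Tuv\Bigl(L_a^{(n)}\,\bigl[L_1^{(n)},L_2^{(n)}\bigr]\Bigr)=\kappa\,n
\qquad\text{for all } n\in\N .
\]
\end{prop}

\begin{proof}
Consider the one-form $\vartheta=U^{-n}\dd(U^n)$ in the variables $(k_1,k_2,a,s)$. From $\dd\vartheta=-\vartheta^2$ and cyclicity we get $\dd\,\Tuv(\vartheta^3)=-\Tuv(\vartheta^4)=0$. By Proposition~\ref{prop:twist}~(iii), all four coefficients of $\Tuv(\vartheta^3)$ are independent of $k_1$, $k_2$ and $a$. Closedness then says that the coefficient of $\dd k_1\wedge\dd k_2\wedge\dd a$ is independent of $s$. This coefficient is three times the quantity we want, so we may set $s=0$.

There $M_p$ is a Fourier multiplier. On the eigenspace $\Lambda=\pm1$ its symbol is $\ii\eta_\pm^\times$ with
\[
\eta_\pm=\pm(\xi+k)+a\,e_3 .
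\]
The sign occurs in the derivatives with respect to $k_1$ and $k_2$, but not in the one with respect to $a$. Hence both eigenspaces contribute equally. With $V(\eta):=u^n(\ii\eta^\times)$ we obtain
\begin{align}\label{eq:free}
\Tuv\Bigl(L_a^{(n)}\bigl[L_1^{(n)},L_2^{(n)}\bigr]\Bigr)
=\frac{2}{3\,(2\pi)^3}\int_{\R^3}\tr\bigl(V^{-1}\dd V\bigr)^3 .
\end{align}
The eigenvalues of $\ii\eta^\times$ are $0$ and $\pm|\eta|$, and only the one which has the sign of $J$ can enter $J$. Let $q$ be its eigenprojection, which depends only on $\eta/|\eta|$. Then $V=1+(z-1)q$, where $z=z(|\eta|)$ runs $n$ times around the unit circle and equals $1$ near $0$ and near $\infty$. Using $q\,(\dd q)\,q=0$, one finds
\[
\tr\bigl(V^{-1}\dd V\bigr)^3=3\,\frac{(z-1)^2}{z^2}\,\dd z\wedge\tr\bigl(q\,\dd q\wedge\dd q\bigr).
\]
The integral over $z$ is $\pm4\pi\ii n$. Up to conjugation, $\ran q$ is the tangent bundle of the sphere viewed as a complex line bundle. Its Chern number is $\pm2$, so the angular integral is $\pm4\pi\ii$. The signs do not depend on $n$, and \eqref{eq:free} has modulus $2\cdot16\pi^2n/(2\pi)^3=4n/\pi$.
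\end{proof}

\subsection{Relation to the mean square displacement}

Up to a factor, $L_j^{(n)}=\ii\,(X_j-U^{-n}X_jU^n)$ is the displacement after $n$ steps of $U$. We compare it with the displacement under the physical dynamics by a Kubo-type formula (cf.\ \cite{BES94}).

\begin{lem}\label{lem:compare}
Suppose $g=1$ on $J$. Then
\[
\|L_j^{(n)}\|_2^2\le C\,\bigl(1+\overline{m}_2(T)\bigr)
\qquad\text{for } j=1,2,3 \text{ and } 1\le n\le T .
\]
\end{lem}

\begin{proof}
Let $Q=1_S(M)$, where $S\subset\R\setminus\{0\}$ is a compact neighborhood of $\supp g$. The velocity $v_j=w^{-1/2}A_jw^{-1/2}$ is bounded, and $\tilde v_j:=v_j-Q^\perp v_jQ^\perp$ lies in $\Lp^2$ by Lemma~\ref{lem:dos}. Let $\sigma_j$ be the joint spectral measure of $\tilde v_j$ for left and right multiplication by $M$.

If $\supp\varphi\subseteq\supp g$, the factorization $\varphi=\varphi\,\eta$ with $\supp\eta\subseteq S$ shows $Q^\perp\partial_j\varphi(M)Q^\perp=0$. We insert $\partial_j(M-z)^{-1}=-(M-z)^{-1}v_j(M-z)^{-1}$ into the Helffer--Sj\"ostrand formula, where we may thus replace $v_j$ by $\tilde v_j$. This gives
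\begin{align}\label{eq:kubo}
\|\partial_j\varphi(M)\|_2^2=\int_{\R^2}\dd\sigma_j(x,y)\,
\Bigl|\frac{\varphi(x)-\varphi(y)}{x-y}\Bigr|^2 ,
\end{align}
with the quotient read as $\varphi'(x)$ on the diagonal.

For $\varphi=u^n-1$ the integrand vanishes unless $x\in J$ or $y\in J$, and it is at most $C\min\{T,|x-y|^{-1}\}^2$. On the other hand, for $x\in J$ and any $y$,
\begin{align*}
\frac1T\int_0^T\dd t\,|\varphi_t(x)-\varphi_t(y)|^2
&\ge 1-\Bigl|\frac1T\int_0^T\dd t\;\e^{-\ii t(x-y)}\Bigr|^2\\
&\ge c\,\min\{1,T|x-y|\}^2 ,
\end{align*}
and $|\varphi_t'(x)|=t$. The same holds with $x$ and $y$ exchanged. Hence $\|\partial_j(U^n)\|_2^2$ is bounded by a multiple of the time average of $\|\partial_j\varphi_t(M)\|_2^2$, and \eqref{eq:moments} finishes the proof.
\end{proof}

\section{Absence of dynamical localization}\label{sec:deloc}

We fix a window $g$ and an interval $J$ on which $g=1$. The sum rule alone does not force $L_1^{(n)}$ or $L_2^{(n)}$ to grow. Indeed, localized eigenvalues do move with $a$, so $L_a^{(n)}$ can be of order $n$. We need to know how they move.

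\subsection{The effect of the twist on eigenspaces}

Let $\mathfrak{E}_\lambda:=w^{-1/2}\ran P_\lambda$ be the space of square-integrable solutions of $\Rot\,\Psi=\lambda w\Psi$. We call a sesquilinear form on $\mathfrak{E}_\lambda$ \emph{scalar} if it is a multiple of $\langle\Psi,w\Phi\rangle$.

\begin{lem}[No splitting]\label{lem:nosplit}
Almost surely, for all $\gamma\in\Z^3$ and all eigenvalues $\lambda\in J$, the form $\langle\Psi,(\partial_{\theta_\gamma}w)\Phi\rangle$ is scalar on $\mathfrak{E}_\lambda$. It vanishes if $\dim\mathfrak{E}_\lambda=\infty$.
\end{lem}

\begin{proof}
Freeze all variables except $t=\theta_\gamma$, and write $w_t$ for the weight. If the first claim fails at $t$, there are $\lambda\in J$ and normalized $\Psi,\Phi\in\mathfrak{E}_\lambda$ with
\begin{align}\label{eq:bad}
\langle\Psi,w_t\Phi\rangle=0,\qquad\langle\Psi,w_t'\Phi\rangle\ne0 .
\end{align}
Assume this happens for uncountably many $t$, and choose one tuple $(t,\lambda,\Psi,\Phi)$ for each. An uncountable subset of a separable metric space has a non-isolated point. So one of these tuples is the limit of others $(t_n,\lambda_n,\Psi_n,\Phi_n)$ with $t_n\ne t$. For $\Xi_n=\Psi_n$ or $\Xi_n=\Phi_n$, the symmetry of $\Rot$ gives $\lambda\langle\Psi,w_t\Xi_n\rangle=\lambda_n\langle\Psi,w_{t_n}\Xi_n\rangle$, that is
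\[
\frac{\lambda-\lambda_n}{t_n-t}\,\langle\Psi,w_t\Xi_n\rangle
=\lambda_n\Bigl\langle\Psi,\frac{w_{t_n}-w_t}{t_n-t}\,\Xi_n\Bigr\rangle .
\]
The choice $\Xi_n=\Psi_n$ shows that the quotient on the left converges. The choice $\Xi_n=\Phi_n$ then yields $\lambda\langle\Psi,w_t'\Phi\rangle=0$, contradicting \eqref{eq:bad}.

The set of exceptional $\omega$ is the projection of a Borel set of tuples $(\omega,\lambda,\Psi,\Phi)$, and hence measurable for the completed measure. Its sections in the variable $\theta_\gamma$ are countable, so it is a null set by Fubini's theorem.

Finally, $\partial_{\theta_\gamma}w$ is supported in a ball. By Lemma~\ref{lem:dos} the form is therefore compact, and a compact scalar form on an infinite-dimensional space is zero.
\end{proof}

\begin{prop}[Ward identity]\label{prop:ward}
Almost surely, $P_\lambda L_aP_\lambda=\ell(\lambda)\,P_\lambda$ for all eigenvalues $\lambda\in J$, where $\ell(\lambda)\in\C$ vanishes if $\lambda$ has infinite multiplicity.
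\end{prop}

\begin{proof}
Let $\Psi,\Phi\in\mathfrak{E}_\lambda$, $\psi=w^{1/2}\Psi$ and $\phi=w^{1/2}\Phi$. Differentiating \eqref{eq:resolvent} and using $(\Rot-zw)^{-1}w\Phi=(\lambda-z)^{-1}\Phi$, we get
\[
\langle\psi,\partial_a(M-z)^{-1}\phi\rangle=-\frac{B(\Psi,\Phi)}{(\lambda-z)^2},
\qquad
B(\Psi,\Phi):=\bigl\langle\Psi,(\Lambda A_3-\lambda\,\partial_aw)\Phi\bigr\rangle ,
\]
where $\partial_aw=\sum_\gamma(\gamma_3-x_3)\,\partial_{\theta_\gamma}w$. Thus $\langle\psi,L_a\phi\rangle=\overline{u(\lambda)}\,u'(\lambda)\,B(\Psi,\Phi)$, and it suffices to study $B$.

For real $f\in\Cc(\R^3)$ define
\[
B_f(\Psi,\Phi):=\Bigl\langle\Psi,\Bigl(\Lambda A\cdot\nabla f-\lambda\sum_\gamma\bigl(f(\gamma)-f\bigr)\,\partial_{\theta_\gamma}w\Bigr)\Phi\Bigr\rangle .
\]
Assumption~\ref{ass:duality}~(ii) implies $\sum_\gamma\partial_{\theta_\gamma}w=\ii[\Lambda,w]$. Together with $\ii[\Rot,\Lambda f]=\Lambda A\cdot\nabla f$ and the eigenvalue equation, this gives
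\[
\langle\Psi,\Lambda A\cdot\nabla f\,\Phi\rangle
=\ii\lambda\langle\Psi,f\,[w,\Lambda]\Phi\rangle
=-\lambda\sum_\gamma\langle\Psi,f\,(\partial_{\theta_\gamma}w)\Phi\rangle .
\]
Consequently
\[
B_f(\Psi,\Phi)=-\lambda\sum_\gamma f(\gamma)\,\langle\Psi,(\partial_{\theta_\gamma}w)\Phi\rangle
\]
is a finite linear combination of the forms from Lemma~\ref{lem:nosplit}. Now take $f(x)=x_3\,\eta(x/R)$, where $\eta\in\Cc(\R^3)$ equals $1$ near the origin. These functions are Lipschitz uniformly in $R$, so $B_f(\Psi,\Phi)\to B(\Psi,\Phi)$ as $R\to\infty$ by dominated convergence. Hence $B$ is scalar, and it vanishes if $\dim\mathfrak{E}_\lambda=\infty$.
\end{proof}

\subsection{Consequences of a bounded mean square displacement}

The following is a standard application of the RAGE theorem.

\begin{lem}\label{lem:rage}
Suppose $\liminf_{T\to\infty}\overline{m}_2(T)<\infty$. Then almost surely the spectrum of $M$ in $J$ is pure point, and $\ran P_\lambda\subset\mathfrak{D}(|X|)$ for every eigenvalue $\lambda\in J$ of finite multiplicity.
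\end{lem}

\begin{proof}
Let $X_R=\min\{|X|,R\}$. The function $R^2-X_R^2$ has compact support, so its product with $1_{\supp g}(M)$ is almost surely compact. The RAGE theorem gives
\begin{multline*}
\lim_{T\to\infty}\frac1T\int_0^T\dd t\,\|X_R\,\e^{-\ii tM}g(M)\chi_0\|_{\HS}^2\\
=R^2\,\|P_{\mathrm{c}}\,g(M)\chi_0\|_{\HS}^2+\sum_\lambda g(\lambda)^2\,\|X_RP_\lambda\chi_0\|_{\HS}^2 ,
\end{multline*}
where $P_{\mathrm{c}}$ projects onto the continuous subspace. By Fatou's lemma the expectation of the right-hand side is bounded uniformly in $R$. Hence almost surely $P_{\mathrm{c}}P\chi_0=0$ and $\ran P_\lambda\chi_0\subset\mathfrak{D}(|X|)$ for all $\lambda\in J$. By stationarity the same is true for every $\chi_\gamma$. If $\ran P_\lambda$ is finite-dimensional, it is spanned by the ranges of the $P_\lambda\chi_\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By the sum rule and \eqref{eq:corner}, $1_J(M)$ is non-zero in $\Alg$ for every admissible $J$. In the ergodic case the spectrum is almost surely constant, and (ii) follows.

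To prove (i), assume $\liminf_{T\to\infty}\overline{m}_2(T)<\infty$. We will show that $\kappa=0$.

\medskip
\noindent
\emph{Step 1: The displacements.} By Lemma~\ref{lem:compare}, $L_j^{(n)}$ is bounded in $\Lp^2$ uniformly in $n$. So are the skew-adjoint operators
\[
\xi_j^N:=\frac1N\sum_{n=1}^NL_j^{(n)}\in\Alg .
\]
By \eqref{eq:cocycle}, $(1-\alpha)\xi_j^N=L_j-N^{-1}\alpha\bigl(L_j^{(N)}\bigr)$. Any weak limit point thus solves $(1-\alpha)\xi_j=L_j$. We choose the solution $\xi_j\in\Lp^2$ which is orthogonal to $\ker(1-\alpha)$. Then the mean ergodic theorem yields
\begin{align}\label{eq:xi}
L_j^{(n)}=\xi_j-\alpha^n\xi_j,
\qquad
\frac1N\sum_{n=1}^N\alpha^n\xi_j\to0,
\qquad
\xi_j^N\to\xi_j\quad\text{in }\Lp^2 .
\end{align}

\noindent
\emph{Step 2: The twist.} The operators $V_n:=L_a^{(n)}/n$ are bounded by $\|L_a\|$ and converge in $\Lp^2$ to an $\alpha$-invariant limit $V$. By Lemma~\ref{lem:rage}, $U$ almost surely has pure point spectrum, with eigenprojections $P^\perp$ and $P_\lambda$, $\lambda\in J$. So $V_n$ also converges strongly to the block-diagonal part of $L_a$. Equation~\eqref{eq:corner} and Proposition~\ref{prop:ward} identify
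\[
V=\sum_{\lambda\in\Sigma}\ell(\lambda)\,P_\lambda ,
\]
where $\Sigma$ is the random set of eigenvalues in $J$ of finite multiplicity. The function $\ell(\lambda)=\Tr(P_\lambda L_a)/\Tr P_\lambda$ is bounded, measurable and invariant under $\tau$.

\medskip
\noindent
\emph{Step 3: The limit of the sum rule.} For any $Y\in\Alg\cap\Lp^2$,
\[
\bigl\|(V_n-V)\,L_j^{(n)}\bigr\|_2\le2\,\|V_n-V\|_2\,\|Y\|+4\,\|L_a\|\,\|\xi_j-Y\|_2 .
\]
Such $Y$ are dense, so the left-hand side tends to $0$. Proposition~\ref{prop:sumrule} now gives
\[
\kappa=\lim_{n\to\infty}\Tuv\Bigl(V\,\bigl[\xi_1-\alpha^n\xi_1\,,\,\xi_2-\alpha^n\xi_2\bigr]\Bigr).
\]
We expand the commutator and take the Ces\`aro mean in $n$. The two mixed terms disappear by \eqref{eq:xi}, and the other two coincide because $\alpha V=V$. Therefore
\begin{align}\label{eq:kappa}
\kappa=2\,\Tuv\bigl(V[\xi_1,\xi_2]\bigr)=2\lim_{N\to\infty}\Tuv\bigl(V[\xi_1^N,\xi_2^N]\bigr).
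\end{align}

\noindent
\emph{Step 4: Decomposition into eigenspaces.} Put $\rho_0(\lambda):=\Tr(\chi_0P_\lambda)/\Tr P_\lambda$. By Lemma~\ref{lem:transport} and skew-adjointness,
\begin{align}\label{eq:decomp}
\Tuv\bigl(V[\xi_1^N,\xi_2^N]\bigr)
=-2\ii\;\E\sum_{\lambda\in\Sigma}\rho_0(\lambda)\,\ell(\lambda)\;
\mathrm{Im}\,\bigl\langle\xi_1^NP_\lambda,\xi_2^NP_\lambda\bigr\rangle_{\HS} .
\end{align}
Applied to $Y^*Y$, the same lemma gives
\[
\E\sum_{\lambda\in\Sigma}\rho_0(\lambda)\,\|YP_\lambda\|_{\HS}^2\le\|Y\|_2^2 .
\]
So the families $(\xi_j^NP_\lambda)_{\omega,\lambda}$ converge as $N\to\infty$ in the Hilbert norm defined by the left-hand side.

We can compute the limit pointwise. If $\lambda\in\Sigma$ and $\psi\in\ran P_\lambda$, then $\psi\in\mathfrak{D}(X_j)$ and $L_j^{(n)}\psi=\ii\bigl(1-u(\lambda)^nU^{-n}\bigr)X_j\psi$. The mean ergodic theorem for $U$ yields $\xi_j^NP_\lambda\to\ii P_\lambda^\perp X_jP_\lambda$. For an orthonormal basis $\{\psi_l\}$ of $\ran P_\lambda$ we have
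\[
\bigl\langle P_\lambda^\perp X_1P_\lambda,P_\lambda^\perp X_2P_\lambda\bigr\rangle_{\HS}
=\sum_l\int_{\R^3}\dd x\;x_1x_2\,|\psi_l(x)|^2-\Tr\bigl(P_\lambda X_1P_\lambda\,P_\lambda X_2P_\lambda\bigr).
\]
Both terms are real, the second being the trace of a product of two finite hermitian matrices. Thus \eqref{eq:decomp} tends to $0$, and \eqref{eq:kappa} contradicts $|\kappa|=4/\pi$. \qed

\subsection{Comparison to existing literature}\label{sec:literature}

The use of topological invariants to exclude localization goes back to the quantum Hall effect \cite{BES94}. Germinet, Klein and Schenker proved dynamical delocalization at some energy in each Landau band \cite{GKS07}, and \cite{PRR26} treats Chern insulators. The closest rigorous results we know concern boundary states of topological insulators on a lattice. There a non-zero invariant rules out the Aizenman--Molchanov bound or related decay conditions, see \cite[Section~6.6]{PS16} and \cite[Section~5.5]{SS22}. Our winding number is modeled on the odd Chern numbers in these works. However, one of its derivations is not a commutator with a position operator, and this is why Proposition~\ref{prop:ward} is needed. For Maxwell operators, related invariants have been applied to interfaces between periodic media \cite{FS26}.

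For self-dual media, the absence of localization was predicted in \cite{MA24}. That a symmetry of the ensemble can protect transport is also an idea from physics \cite{RKS12,FHEA14}. In particular, it has been argued that Weyl semimetals do not localize even when disorder couples their nodes \cite{YB24,Bur26}, and in our setting the two helicities take the place of the nodes. These arguments are not rigorous, and we do not use them.

Much stronger conclusions, namely absolutely continuous spectrum and diffusion, have recently been reported for the lattice Anderson model at \emph{weak} disorder \cite{OAI26,QD26}. Theorem~\ref{thm:main} needs no small parameter and covers all frequencies, but it does not determine the spectral type, and we have rates only for self-dual media. It does not apply to purely dielectric disorder, for which localization can occur \cite{FK97}.

\section{Transport in self-dual media}\label{sec:rates}

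If the medium is self-dual, then $w_p$ does not depend on $a$ and $\Lambda$ commutes with $M_p$. Hence $L_a^{(n)}=\Lambda L_3^{(n)}$, and all three factors in the sum rule are displacements. H\"older's inequality gives
\begin{align}\label{eq:cubic}
\sum_{j=1}^3\|L_j^{(n)}\|_3^3\ge\frac{6n}{\pi}
\end{align}
for \emph{every} admissible interval $J$.

\subsection{Proof of Theorem~\ref{thm:rates}~(i)}

Let $\mu_j$ be the spectral measure on $(-\pi,\pi]$ of the unitary $\alpha$ in the vector $L_j\in\Lp^2$, and let $d_n(\nu)=\sum_{m=0}^{n-1}\e^{\ii m\nu}$. Fix $j$ and $n$, and put
\[
Y_m:=\frac1m\sum_{l=0}^{m-1}\alpha^l\bigl(L_j^{(n)}\bigr),
\qquad \Gamma:=1+\|L_j\| .
\]
Since $(1-\alpha^l)L_j^{(n)}=(1-\alpha^n)L_j^{(l)}$, we have $\|L_j^{(n)}-Y_m\|\le m\Gamma$. By \eqref{eq:distribution}, the distribution function $N$ of $L_j^{(n)}$ thus satisfies
\[
N(2m\Gamma)\le(m\Gamma)^{-2}\,\|Y_m\|_2^2 .
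\]
Moreover, $s^2N(s)\le\|Y_1\|_2^2$ for all $s$, and $N(s)=0$ for $s\ge n\Gamma$. Splitting $3\int\dd s\,s^2N(s)$ at the points $2m\Gamma$ leads to
\begin{align*}
\|L_j^{(n)}\|_3^3\le C\sum_{m=1}^n\|Y_m\|_2^2
&=C\int\dd\mu_j(\nu)\,|d_n(\nu)|^2\sum_{m=1}^n\frac{|d_m(\nu)|^2}{m^2}\\
&\le C\int\dd\mu_j(\nu)\,\min\{n,|\nu|^{-1}\}^3 .
\end{align*}
For $T\in\N$ and $|\nu|\le\pi$ one has the elementary estimates
\[
\sum_{n=1}^T\frac{\min\{n,|\nu|^{-1}\}^3}{n^2}
\le C\min\{T,|\nu|^{-1}\}^2
\le\frac{C}{T}\sum_{n=1}^T|d_n(\nu)|^2 .
\]
We divide \eqref{eq:cubic} by $n^2$, sum over $n\le T$ and apply Lemma~\ref{lem:compare}:
\[
\ln T\le\frac CT\sum_{j=1}^3\sum_{n=1}^T\|L_j^{(n)}\|_2^2\le C\,\bigl(1+\overline{m}_2(T')\bigr)
\qquad\text{for all real } T'\ge T .
\]
This proves (i). \qed

\subsection{Proof of Theorem~\ref{thm:rates}~(ii)}

Here we take $n=1$ and use narrow intervals $J_\lambda=(\lambda,\lambda+T^{-1})$. We let $\lambda$ run through a fixed interval $I$, chosen so that $g=1$ on all $J_\lambda$ when $T$ is large. Write $U_\lambda$ for the associated unitary and put $r_\lambda:=\Tuv\bigl(1_{J_\lambda}(M)\bigr)$. By Lemma~\ref{lem:dos}, $\int_I\dd\lambda\,r_\lambda\le C/T$.

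By \eqref{eq:corner}, the support projection of $L_j$ has trace at most $2r_\lambda$, whence $\|L_j\|_3^3\le(2r_\lambda)^{1/4}\|L_j\|_4^3$. Furthermore, $L_j^2$ is the selfadjoint part of $U_\lambda^{-1}\partial_j^2U_\lambda=L_j^2+\partial_jL_j$, so that $\|L_j\|_4^4\le\|\partial_j^2U_\lambda\|_2^2$. Integrating \eqref{eq:cubic} over $I$ and using H\"older's inequality, we arrive at
\begin{align}\label{eq:narrow}
\sum_{j=1}^3\int_I\dd\lambda\,\|\partial_j^2U_\lambda\|_2^2\ge c\,T^{1/3}.
\end{align}
Let $h$ be the Schwartz function with $\e^{2\pi\ii F(x)}-1=\int\dd t\,h(t)\,\e^{-\ii tx}$. For $\lambda\in I$,
\[
U_\lambda-1=\frac1T\int_\R\dd t\;h(t/T)\,\e^{\ii t\lambda}\,\varphi_t(M).
\]
Plancherel's theorem for $\Lp^2$-valued functions, \eqref{eq:narrow} and \eqref{eq:moments} imply
\[
\frac1T\int_\R\dd t\;|h(t/T)|^2\,\bigl(1+m_4(|t|)\bigr)\ge c\,T^{4/3}
\]
for all large $T$. As $m_4$ is locally bounded, this excludes $m_4(t)=o(t^{4/3})$. \qed

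\appendix
\section{The trace per unit volume}\label{app}

A measurable family $Y=(Y_\omega)$ of operators on $L^2(\R^3,\C^6)$ is \emph{covariant} if $Y_{\tau_\delta\omega}$ is the translate of $Y_\omega$ by $\delta$. Modulo null sets, the essentially bounded covariant families form a von Neumann algebra $\Alg$, on which $\Tuv$ is a faithful, normal, semifinite trace (see e.~g.\ \cite{BGKS05,LPV07}). We have $\|Y\|_2^2=\E\|Y\chi_0\|_{\HS}^2$, and a Fourier multiplier with symbol $y$ has trace $(2\pi)^{-3}\int\dd\xi\,\tr y(\xi)$.

The norms $\|Y\|_p=\Tuv(|Y|^p)^{1/p}$ obey H\"older's inequality. The distribution function $N_Y(s):=\Tuv\bigl(1_{(s,\infty)}(|Y|)\bigr)$ satisfies \cite{FaK86}
\begin{align}\label{eq:distribution}
\|Y\|_p^p=p\int_0^\infty\dd s\;s^{p-1}N_Y(s),
\qquad
N_{Y+Z}(s+t)\le N_Y(s)+N_Z(t).
\end{align}

The last fact we need is an instance of the mass transport principle (cf.\ \cite{BLPS99}). As before, $\Sigma$ is the set of eigenvalues of $M$ in $J$ of finite multiplicity, and we put $\rho_\delta(\lambda):=\Tr(\chi_\delta P_\lambda)/\Tr P_\lambda$. The map $(\omega,\lambda)\mapsto P_\lambda$ is weakly measurable. Sums over $\Sigma$ with weight $\rho_\delta$ are integrals against the random measure $\Tr\bigl(\chi_\delta1_{(\cdot)}(M)\chi_\delta\bigr)$, so they are measurable in $\omega$.

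\begin{lem}[Mass transport]\label{lem:transport}
Let $f_\omega(\lambda)$ be bounded, measurable, invariant under $\tau$ and zero for $\lambda\notin\Sigma$. Then for all $Y\in\Alg$,
\[
\Tuv\bigl(f(M)\,Y\bigr)=\E\sum_{\lambda\in\Sigma}\rho_0(\lambda)\,f(\lambda)\,\Tr(P_\lambda Y).
\]
\end{lem}

\begin{proof}
By stationarity,
\[
t(\gamma,\delta):=\E\,\bigl\langle P\chi_\gamma\,,\,(f\rho_\delta)(M)\,PY\chi_\gamma\bigr\rangle_{\HS}
\]
depends only on $\gamma-\delta$. Since $P,PY\in\Lp^2$ and $\sum_\delta\rho_\delta=1$ on $\Sigma$, the series $\sum_\delta t(0,\delta)$ converges absolutely to the left-hand side. On the other hand, the trace norm of $(f\rho_0)(M)$ is at most $\|f\|_\infty\Tr(\chi_0P\chi_0)$, which has finite expectation. Hence $\sum_\gamma t(\gamma,0)=\E\Tr\bigl((f\rho_0)(M)\,Y\bigr)$, and this is the right-hand side.
\end{proof}

\begin{thebibliography}{BGKS05}

\bibitem[BES94]{BES94} J.~Bellissard, A.~van Elst and H.~Schulz-Baldes. \emph{The noncommutative geometry of the quantum Hall effect}. J.~Math. Phys. \textbf{35}, 5373--5451, 1994.

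\bibitem[BLPS99]{BLPS99} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. \emph{Group-invariant percolation on graphs}. Geom. Funct. Anal. \textbf{9}, 29--66, 1999.

\bibitem[BS87]{BS87} M.~Sh.~Birman and M.~Z.~Solomyak. \emph{$L_2$-theory of the Maxwell operator in arbitrary domains}. Russian Math. Surveys \textbf{42}, 75--96, 1987.

\bibitem[BGKS05]{BGKS05} J.-M.~Bouclet, F.~Germinet, A.~Klein and J.~Schenker. \emph{Linear response theory for magnetic Schr\"odinger operators in disordered media}. J.~Funct. Anal. \textbf{226}, 301--372, 2005.

\bibitem[Bur26]{Bur26} A.~A.~Burkov. \emph{Anderson localization in topological metals}. arXiv:2609.16124.

\bibitem[DL14]{DL14} G.~De Nittis and M.~Lein. \emph{The perturbed Maxwell operator as pseudodifferential operator}. Doc. Math. \textbf{19}, 63--101, 2014.

\bibitem[FaK86]{FaK86} T.~Fack and H.~Kosaki. \emph{Generalized $s$-numbers of $\tau$-measurable operators}. Pacific J.~Math. \textbf{123}, 269--300, 1986.

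\bibitem[FS26]{FS26} T.~Feistl and H.~Schulz-Baldes. \emph{Bulk-interface correspondence for lossless topological photonic crystals}. arXiv:2612.01223.

\bibitem[FC+13]{FC13} I.~Fernandez-Corbaton et al. \emph{Electromagnetic duality symmetry and helicity conservation for the macroscopic Maxwell's equations}. Phys. Rev. Lett. \textbf{111}, 060401, 2013.

\bibitem[FK97]{FK97} A.~Figotin and A.~Klein. \emph{Localization of classical waves II: Electromagnetic waves}. Commun. Math. Phys. \textbf{184}, 411--441, 1997.

\bibitem[FHEA14]{FHEA14} I.~C.~Fulga, B.~van Heck, J.~M.~Edge and A.~R.~Akhmerov. \emph{Statistical topological insulators}. Phys. Rev.~B \textbf{89}, 155424, 2014.

\bibitem[GKS07]{GKS07} F.~Germinet, A.~Klein and J.~Schenker. \emph{Dynamical delocalization in random Landau Hamiltonians}. Ann. of Math. \textbf{166}, 215--244, 2007.

\bibitem[KRS02]{KRS02} J.~Kellendonk, T.~Richter and H.~Schulz-Baldes. \emph{Edge current channels and Chern numbers in the integer quantum Hall effect}. Rev. Math. Phys. \textbf{14}, 87--119, 2002.

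\bibitem[LPV07]{LPV07} D.~Lenz, N.~Peyerimhoff and I.~Veseli\'c. \emph{Groupoids, von Neumann algebras and the integrated density of states}. Math. Phys. Anal. Geom. \textbf{10}, 1--41, 2007.

\bibitem[MA24]{MA24} T.~Micklitz and A.~Altland. \emph{Topology in the random scattering of light}. arXiv:2405.13277.

\bibitem[OAI26]{OAI26} OpenAI. \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}. Preprint, 2026.

\bibitem[PRR26]{PRR26} G.~Panati, C.~Rojas-Molina and V.~Rossi. \emph{Dynamical delocalization in disordered 2D Chern insulators}. arXiv:2604.27194.

\bibitem[PS16]{PS16} E.~Prodan and H.~Schulz-Baldes. \emph{Bulk and Boundary Invariants for Complex Topological Insulators}. Springer, 2016.

\bibitem[QD26]{QD26} \emph{Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model}. arXiv:2612.44282.

\bibitem[RKS12]{RKS12} Z.~Ringel, Y.~E.~Kraus and A.~Stern. \emph{The strong side of weak topological insulators}. Phys. Rev.~B \textbf{86}, 045102, 2012.

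\bibitem[SS22]{SS22} H.~Schulz-Baldes and T.~Stoiber. \emph{Harmonic Analysis in Operator Algebras and its Applications to Index Theory and Topological Solid State Systems}. Springer, 2022.

\bibitem[Y+23]{Y23} A.~Yamilov et al. \emph{Anderson localization of electromagnetic waves in three dimensions}. Nature Physics \textbf{19}, 1308--1313, 2023.

\bibitem[YB24]{YB24} J.~Yi and A.~A.~Burkov. \emph{Absence of localization in Weyl semimetals}. arXiv:2402.14063.

\end{thebibliography}
\end{document}
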